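\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb, hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\G}{{\sf G}}
\newcommand{\B}{{\sf B}}
\newcommand{\Par}{{\sf P}}
\newcommand{\T}{{\sf T}}
\newcommand{\U}{{\sf U}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\Zon}{{\tt Zon}}
\newcommand{\Hilb}{{\tt Hilb}}
\newcommand{\Poly}{{\tt Poly}}
\newcommand{\live}{{\tt live}}
\DeclareMathOperator{\Pic}{Pic}
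\DeclareMathOperator{\divisor}{div}

\begin{document}
\pagestyle{plain}

\title{Square-free positivity in the equivariant $K$-theory of flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that each root is needed only once in the positivity theorem of [D.~Anderson-S.~Griffeth-E.~Miller '11]. Precisely, for every $\G/\Par$, each Schubert structure constant in torus-equivariant $K$-theory is, up to a predictable sign, a sum of products with one factor per positive root $\alpha$. That factor is either $e^{-\alpha}-1$, or $e^{-r\alpha}$ with $0\leq r\leq 1$. This answers a question of [A.~Knutson '10]. For all flag varieties of type $A$, we deduce the square-free positivity that [O.~Pechenik-A.~Yong '17] proved for Grassmannians and proposed in general. The proof decomposes the Hilbert series of a module of logarithmic forms as though it counted lattice points in a triangulated cone.
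\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Overview}
Let $\G$ be a complex semisimple group of adjoint type. Fix opposite Borel subgroups $\B$ and $\B_-$, with common maximal torus $\T$, and a parabolic subgroup $\Par\supseteq\B$. Write $\Phi^+$ for the roots of $\B$ and $\Lambda$ for the root lattice. The $\T$-fixed points $e_w$ of $X=\G/\Par$ are indexed by the minimal length coset representatives $w$ in the Weyl group. The {\bf Schubert varieties} $X_w=\overline{\B e_w}$ and $X^w=\overline{\B_-e_w}$ have dimension and codimension $\ell(w)$, respectively.

For $\gamma\in\Lambda$, let $t^\gamma:=e^{-\gamma}\in K_\T({\rm pt})$ be the class of the character $-\gamma$. The classes $\OO^w:=[\OO_{X^w}]$ are a basis of $K_\T(X)$ over $K_\T({\rm pt})$. So are the classes $\xi^w:=[\OO_{X^w}(-\partial X^w)]$, where $\partial X^w$ is the complement of the open cell. Define $\OO_w$ and $\xi_w$ in the same way from $X_w$. The {\bf structure constants} are given by
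\[
\OO^u\cdot\OO^v=\sum_w K_{u,v}^w\,\OO^w \qquad\text{and}\qquad \xi^u\cdot\xi^v=\sum_w P_{u,v}^w\,\xi^w.
\]

W.~Graham \cite{Graham} proved that the corresponding constants in equivariant cohomology are nonnegative combinations of products of simple roots. In ordinary $K$-theory the signs alternate, by work of A.~Buch \cite{Buch} for Grassmannians and of M.~Brion \cite{Brion:pos} for every $X$. These results were united by D.~Anderson-S.~Griffeth-E.~Miller \cite{AGM}, who proved conjectures of \cite{Griffeth.Ram, Graham.Kumar}. In terms of
\[
z_\alpha:=t^\alpha-1 \qquad (\alpha\in\Phi^+),
\]
they showed that $(-1)^{\ell(w)-\ell(u)-\ell(v)}K_{u,v}^w\in\ZZ_{\geq 0}[z_\alpha]$, and similarly for $P_{u,v}^w$. Their theorem does not limit how often a root may be used.

In cohomology there is such a limit. A.~Knutson \cite[\S1.3]{Knutson} pointed out that the proof in \cite{Graham} produces products of \emph{distinct} positive roots, and he left open what the $K$-theoretic counterpart of this statement should be. O.~Pechenik-A.~Yong \cite{PY} found a tableau rule for $K_{u,v}^w$ when $X$ is a Grassmannian. They used it to show that, in this case, square-free monomials in the $z_\alpha$ suffice \cite[Corollary~1.5]{PY}. They noted that no geometric reason for this was known, and speculated that the same is true for every $\G/\Par$.

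We recall what else is known. When an explicit formula is available, one can look for the property term by term. There are such formulas for localizations \cite{Willems} and for two-step flag varieties \cite{KZJ}, among other cases. However, for the complete flag variety no positive combinatorial rule is known even in ordinary cohomology; see \cite{Hodges.Yin} for the present state of that problem. On the geometric side, D.~Anderson \cite{Anderson} refined \cite{AGM} by restricting \emph{which} roots occur when there is additional symmetry. That refinement does not bound their multiplicities.

This paper proves a $K$-theoretic counterpart of the distinct roots property for every $\G/\Par$ (Theorem~\ref{thm:main}). In type $A$ it is exactly the statement proposed in \cite{PY}, which therefore holds for all complete and partial flag varieties of ${\sf GL}_n$ (Corollary~\ref{cor:typeA}). The argument is geometric, so it also supplies the explanation that was missing for Grassmannians. In the other types our theorem allows fractional exponents, and we do not settle the literal statement of \cite{PY} there; see Corollary~\ref{cor:alltypes} and Example~\ref{exa:B2}.

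We use the Kawamata-Viehweg vanishing theorem, which was brought to this subject in \cite{Brion:pos}. We move a Schubert variety by the unipotent radical of $\B$, as in \cite{AGM, Anderson}. Those two papers then select a general translate inside a mixing space. Instead, we retain the entire family of translates and study one graded module over the coordinate ring of the unipotent radical. We filter this module in the manner of jumping coefficients of multiplier ideals \cite{ELSV}, one coordinate at a time. There is one coordinate per positive root, and that is why no root is repeated. The outcome resembles R.~Stanley's decomposition of the lattice points of a cone by means of a triangulation \cite{Stanley}. (Zonotopes also occur in the work of A.~McCabe-G.~Smith \cite{McCabe.Smith} on asymptotics of Hilbert series.)

\subsection{Zonotopal monomials}\label{sec:zonotopal}
The {\bf zonotope} of $F\subseteq\Phi^+$ is
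\[
\Zon(F):=\Big\{\sum_{\alpha\in F}r_\alpha\alpha \ :\ 0\leq r_\alpha\leq 1\Big\}.
\]
A {\bf zonotopal monomial} is an element of $K_\T({\rm pt})$ of the form
\begin{equation}\label{eqn:zonmon}
t^\gamma\prod_{\alpha\in J}z_\alpha, \qquad\text{where $J\subseteq\Phi^+$ and $\gamma\in\Lambda\cap\Zon(\Phi^+\setminus J)$.}
\end{equation}
Thus each $\alpha\in J$ contributes the single factor $t^\alpha-1$, and each $\alpha\notin J$ contributes the single factor $t^{r_\alpha\alpha}$. A Laurent polynomial is {\bf zonotopally positive} if it is a finite (possibly empty) sum of zonotopal monomials. It is {\bf square-free positive} if it is such a sum with every $\gamma$ equal to $0$.

\subsection{The main theorem}

\begin{theorem}[Main Theorem]\label{thm:main}
For every $X=\G/\Par$, the following are zonotopally positive:
\begin{itemize}
\item[(I)] $(-1)^{\ell(w)-\ell(u)-\ell(v)}K_{u,v}^w$;
\item[(II)] $(-1)^{\ell(w)-\ell(u)-\ell(v)}P_{u,v}^w$; and
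\item[(III)] $(-1)^{\dim\Omega-\ell(v)}a_v$, where $\Omega\subseteq X$ is any $\T$-stable closed subvariety with rational singularities and $[\OO_\Omega]=\sum_v a_v\OO_v$.
\end{itemize}
\end{theorem}

The exponent $\gamma$ in (\ref{eqn:zonmon}) is a nonnegative integer combination of simple roots. Hence Theorem~\ref{thm:main} implies the three positivity statements \cite[Corollaries~5.1--5.3]{AGM}, which we do not use. Passing to terms of lowest order at $t=1$ recovers the distinct roots property in cohomology.

\begin{corollary}[Square-free positivity in type $A$]\label{cor:typeA}
If $X$ is any variety of complete or partial flags in $\CC^n$, then the Laurent polynomials in {\rm (I)--(III)} are square-free positive.
\end{corollary}

\begin{example}
For ${\rm Gr}_2(\CC^4)$, write $t^\alpha=t_i/t_j$ and $z_{ij}=t_i/t_j-1$ for $i<j$, with the indexing of \cite{PY}. The five terms of \cite[Example~1.4]{PY} add up to
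\[
-K_{(2),(2,1)}^{(2,2)}=\frac{t_3}{t_4}\left(\frac{t_1}{t_4}-1\right)=z_{14}+z_{34}z_{14}.
\]
The middle expression is a single zonotopal monomial. The expansion in $z_{12},z_{23},z_{34}$ alone involves $z_{34}^2$, so the non-simple roots are needed. \qed
\end{example}

\begin{corollary}\label{cor:alltypes}
Let $X=\G/\Par$ be arbitrary, and let $f$ be one of the Laurent polynomials in Theorem~\ref{thm:main}.
\begin{itemize}
\item[(I)] $f$ is a sum of products $\prod_{\alpha\in I}t^\alpha\prod_{\alpha\in J}(t^\alpha-1)$, where $I$ and $J$ are \emph{subsets} of $\Phi^+$. In particular, $f$ can be written as a polynomial in the $z_\alpha$ with nonnegative integer coefficients and degree at most two in each variable.
\item[(II)] If $t^\gamma$ has nonzero coefficient in $f$, then $\gamma$ is a sum of distinct positive roots.
\item[(III)] In types $B$, $C$ and $D$, one can take every $r_\alpha$ in $\{0,\frac12,1\}$.
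\end{itemize}
\end{corollary}

By (II), the Newton polytope of $f$ lies in $\Zon(\Phi^+)$. This bound is attained on $\G/\B$ by $K_{w_0,w_0}^{w_0}=\prod_{\alpha\in\Phi^+}(1-t^\alpha)$. Square-free positivity is equivalent to (I) with the further requirement that $I\cap J=\emptyset$.

Our method is not tied to flag varieties. For instance, the $K$-polynomial of a matrix Schubert variety is an alternating sum over pipe dreams \cite{Knutson.Miller}. A formula of that shape exists for every torus-stable variety of matrices with rational singularities.

\begin{corollary}\label{cor:matrices}
Let $\Omega$ be a closed subvariety of the $p\times q$ matrices that has rational singularities and is stable under scaling rows and columns. Give the $(i,j)$ coordinate the multidegree $a_i/b_j$. Then there are integers $n_J\geq0$ such that the $K$-polynomial of $\Omega$ is
\[
\sum_{J\subseteq[p]\times[q]}(-1)^{|J|-{\rm codim}\,\Omega}\;n_J\prod_{(i,j)\in J}\left(1-\frac{a_i}{b_j}\right).
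\]
\end{corollary}

\subsection{Organization}
Section~\ref{sec:admissible} deduces Theorem~\ref{thm:main} from a statement about varieties that are projective over an affine space (Theorem~\ref{thm:affine}). Section~\ref{sec:structure} proves that statement by induction on dimension, granting three propositions:
\begin{itemize}
\item[(1)] a bound on the degrees of sections, for a variety lying over the origin (Section~\ref{sec:base});
\item[(2)] a positive recurrence that removes one coordinate (Section~\ref{sec:recurrence}); and
\item[(3)] the construction of an input for this recurrence (Section~\ref{sec:initial}).
\end{itemize}
The corollaries are proved in Section~\ref{sec:conjecture}. All schemes are of finite type over $\CC$, varieties are irreducible, and ``snc'' abbreviates ``simple normal crossings''.

\section{Admissible pairs and a reformulation of Theorem~\ref{thm:main}}\label{sec:admissible}

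\subsection{Admissible pairs}
In this subsection, and in Sections~\ref{sec:structure}--\ref{sec:initial}, $\T$ is any torus and $\Lambda$ is its character lattice. A vector on which $\T$ acts by the character $-\gamma$ has {\bf degree} $\gamma$. If the graded pieces $M_\gamma$ of a representation $M$ are finite-dimensional, set $\Hilb(M):=\sum_\gamma(\dim M_\gamma)\,t^\gamma$.

Let $\Aff={\rm Spec}\,\CC[x_1,\ldots,x_N]$, where $x_i$ has degree $\beta_i$. We assume that the $\beta_i$ lie in a common open half-space. For $F\subseteq[N]$, put
\[
\Zon(F):=\sum_{i\in F}[0,1]\,\beta_i\qquad\text{and}\qquad\beta_F:=\sum_{i\in F}\beta_i.
\]
Define zonotopal positivity as in Section~\ref{sec:zonotopal}, with the list $\beta_1,\ldots,\beta_N$ in place of $\Phi^+$.

Suppose $\pi:\Gamma\to\Aff$ is projective and equivariant, and $\LL$ is a $\T$-linearized line bundle on $\Gamma$. Each $H^k(\Gamma,\LL)$ is a finitely generated graded $\CC[\Aff]$-module. Define
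\[
\KK(\Gamma,\LL):=\prod_{i=1}^N(1-t^{\beta_i})\cdot\sum_k(-1)^k\,\Hilb\big(H^k(\Gamma,\LL)\big).
\]
Taking graded free resolutions shows that this is a Laurent polynomial, equal to the restriction of $\pi_*[\LL]\in K_\T(\Aff)$ to the origin. Canonical bundles, and the line bundles of $\T$-stable divisors, always carry their natural linearizations.

Call $(\Gamma,D)$ an {\bf admissible pair} of dimension $d$ if:
\begin{itemize}
\item[(A.1)] $\Gamma$ is a smooth $\T$-scheme of pure dimension $d$, with a projective equivariant morphism $\pi:\Gamma\to\Aff$;
\item[(A.2)] $D$ is a reduced $\T$-stable snc divisor on $\Gamma$, possibly zero; and
\item[(A.3)] there is a morphism $\varphi$ from $\Gamma$ to a projective variety $R$ such that $(\pi,\varphi)$ is generically finite on each component of $\Gamma$, and there is an effective divisor $A$ with support exactly $D$ such that $\OO(A)$ is the pullback of an ample line bundle on $R$.
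\end{itemize}

\begin{theorem}\label{thm:affine}
If $(\Gamma,D)$ is admissible of dimension $d$, then $(-1)^{d-N}\KK(\Gamma,\OO(-D))$ is zonotopally positive.
\end{theorem}

\subsection{The family of translates}
Return to $X=\G/\Par$. We need the following standard facts; see \cite{Brion:lectures, Graham.Kumar, AGM}. First, the equivariant Euler characteristic satisfies $\chi(\OO^u\xi_w)=\chi(\xi^u\OO_w)=\delta_{u,w}$. Therefore
\begin{equation}\label{eqn:pairings}
K_{u,v}^w=\chi(\xi_w\OO^u\OO^v),\qquad P_{u,v}^w=\chi(\OO_w\xi^u\xi^v),\qquad a_v=\chi([\OO_\Omega]\,\xi^v).
\end{equation}

Second, $X_w$ has a $\B$-equivariant Bott-Samelson resolution $g_w:\tX_w\to X_w\subseteq X$, with $\tX_w$ smooth and projective. It is an isomorphism over the open cell. The complement of that cell is an snc divisor $\partial\tX_w$ with $\B$-stable components, and
\[
(g_w)_*[\OO_{\tX_w}]=\OO_w,\qquad (g_w)_*[\OO(-\partial\tX_w)]=\xi_w.
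\]
Moreover, $\partial\tX_w$ is the support of an effective ample divisor. (A $\B$-stable effective ample divisor misses the open orbit. Add $\partial\tX_w$ to a large multiple of it.) The same statements hold for $g^w:\tX^w\to X^w$, with $\B_-$ in place of $\B$.

Let $\U$ be the unipotent radical of $\B$, on which $\T$ acts by conjugation. As a product of root subgroups, $\U$ is an affine space with one coordinate of degree $\alpha$ for each $\alpha\in\Phi^+$. Its origin is the identity. We take $\Aff=\U$, so $N=|\Phi^+|$ and the two notions of zonotopal positivity agree.

Let $Y$ be a smooth projective $\T$-scheme of pure dimension, with a reduced $\T$-stable snc divisor $\partial Y$ and an equivariant map $f:Y\to X$. Define the fiber product
\[
\Gamma(Y,v):=\{(y,b,z)\in Y\times\U\times\tX^v\ :\ f(y)=b\cdot g^v(z)\}.
\]
It is $\T$-stable, and the projection $\pi$ to $\U$ is projective.

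\begin{lemma}\label{lem:family}
Let $\Gamma=\Gamma(Y,v)$.
\begin{itemize}
\item[(I)] $\Gamma$ is smooth over $Y$, and has pure dimension $\dim Y+N-\ell(v)$ if nonempty. The pullbacks of $\partial Y$ and $\partial\tX^v$ are divisors on $\Gamma$ whose sum is reduced and snc.
\item[(II)] If $\LL_1$ and $\LL_2$ are $\T$-linearized line bundles on $Y$ and $\tX^v$, then
\[
\KK(\Gamma,\LL_1\boxtimes\LL_2)=\chi\big(f_*[\LL_1]\cdot g^v_*[\LL_2]\big).
\]
\end{itemize}
\end{lemma}
\begin{proof}
(I): This is the transversality used in \cite{AGM}; we include the argument. Let $S$ be $\tX^v$ or an intersection of components of $\partial\tX^v$. The map $\G\times^{\B_-}S\to X$ is $\G$-equivariant, with smooth source and homogeneous target. By generic smoothness it is smooth. Hence so is its restriction to the open subset $\U\times S$. Now let $S'$ be $Y$ or an intersection of components of $\partial Y$. By base change, $S'\times_X(\U\times S)$ is smooth over $S'$ of relative dimension $N+\dim S-\dim X$. All the assertions follow.

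(II): $\Gamma$ is the preimage of the diagonal under a map $h:Y\times\U\times\tX^v\to X\times X$ of smooth schemes. By (I) it has the expected codimension, so local equations of the diagonal pull back to a regular sequence. Thus $[\OO_\Gamma]=h^*[\OO_{\rm diag}]$. Pushing forward along the smooth projection $Y\times\U\times\tX^v\to\U$ commutes with restricting to the identity, over which $h$ becomes $f\times g^v$. Consequently
\[
\KK(\Gamma,\LL_1\boxtimes\LL_2)=\chi\big(Y\times\tX^v,\ [\LL_1\boxtimes\LL_2]\cdot(f\times g^v)^*[\OO_{\rm diag}]\big).
\]
Now apply the projection formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, given Theorem~\ref{thm:affine}]
For (I) and (II), let $Y=\tX_w\times_X\tX^u$. The map $(y,b,z)\mapsto(b,(b^{-1}y,z))$ is an isomorphism $\Gamma(\tX_w,u)\to\U\times Y$ that respects the pullbacks of both boundaries. So by Lemma~\ref{lem:family}(I), $Y$ is smooth of pure dimension $\ell(w)-\ell(u)$. Also, $\partial\tX_w$ and $\partial\tX^u$ pull back to divisors $\partial_w$ and $\partial^u$ on $Y$ whose sum $\partial Y$ is reduced and snc. Since $Y$ has the expected dimension, $[\OO_Y]=(g_w\times g^u)^*[\OO_{\rm diag}]$ as before. Hence
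\begin{equation}\label{eqn:richardson}
f_*[\OO_Y(-\partial_w)]=\xi_w\OO^u\qquad\text{and}\qquad f_*[\OO_Y(-\partial^u)]=\OO_w\xi^u.
\end{equation}

Let $\Gamma=\Gamma(Y,v)$, so that $d-N=\ell(w)-\ell(u)-\ell(v)$. (If $\Gamma$ is empty, the same formulas show that the coefficients vanish.) Let $D_w$, $D^u$ and $D^v$ be the pullbacks to $\Gamma$ of the three Bott-Samelson boundaries. Being divisors, they contain no component of $\Gamma$.

(I): Take $D=D_w$ and $R=\tX_w$. The map $\Gamma\to\U\times\tX_w$ is injective away from $D^u\cup D^v$. For $A$, pull back an effective ample divisor with support $\partial\tX_w$. Thus $(\Gamma,D)$ is admissible. By (\ref{eqn:pairings}), (\ref{eqn:richardson}) and Lemma~\ref{lem:family}(II), we have $\KK(\Gamma,\OO(-D))=K_{u,v}^w$.

(II): Take $D=D^u+D^v$ and $R=\tX^u\times\tX^v$. The map $\Gamma\to\U\times R$ is injective away from $D_w$. As in (I), the pair is admissible and $\KK(\Gamma,\OO(-D))=P_{u,v}^w$.

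(III): This time let $f:Y\to\Omega$ be a projective equivariant resolution, with $\partial Y=0$. Since $\Omega$ has rational singularities, $f_*[\OO_Y]=[\OO_\Omega]$. Take $\Gamma=\Gamma(Y,v)$, let $D$ be the pullback of $\partial\tX^v$, and let $R=\tX^v$. Each component of $\Gamma$ dominates $Y$, because $\Gamma\to Y$ is smooth. So it meets the preimage of the open set on which $f$ is an isomorphism, and there $\Gamma\to\U\times R$ is injective. Thus $(\Gamma,D)$ is admissible, $d-N=\dim\Omega-\ell(v)$, and $\KK(\Gamma,\OO(-D))=a_v$.

In each case, Theorem~\ref{thm:affine} finishes the proof.
\end{proof}

\section{Structure of the proof of Theorem~\ref{thm:affine}}\label{sec:structure}

We use the relative Kawamata-Viehweg theorem in the following form.

\begin{theorem}[{\cite[Theorem~1-2-3]{KMM}}]\label{thm:KV}
Let $p:V\to S$ be a projective morphism of quasi-projective varieties, with $V$ smooth. Let $\Delta$ be a $\QQ$-divisor on $V$ with snc support and coefficients in $[0,1]$. If $\LL$ is a line bundle and the $\QQ$-divisor class $\LL-\omega_V-\Delta$ is $p$-ample, then $R^kp_*\LL=0$ for $k>0$.
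\end{theorem}

The usual statement has coefficients in $[0,1)$. To allow the coefficient $1$, replace $\Delta$ by $(1-\eta)\Delta$ for small $\eta>0$, which does not disturb ampleness.

Condition (A.3) may be lost on passing to a divisor, so the induction needs a different class of objects. Write $\Pic^\T(V)_\QQ$ for the group of $\T$-linearized line bundles on $V$, tensored with $\QQ$ and written additively. We regard $\gamma\in\Lambda$ as the trivial line bundle with a generator of degree $\gamma$, and extend this to $\Lambda_\QQ$. An {\bf adjoint datum} is a tuple $(V,\Sigma,\LL,\HH,\gamma)$ such that:
\begin{itemize}
\item[(D.1)] $V$ is a smooth $\T$-variety with a projective equivariant morphism to $\Aff$;
\item[(D.2)] $\Sigma$ is a reduced $\T$-stable snc divisor on $V$ that contains the zero set of each $x_i$ that is not identically zero on $V$;
\item[(D.3)] $\HH\in\Pic^\T(V)_\QQ$ is ample, and $\gamma\in\Lambda_\QQ$; and
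\item[(D.4)] $\LL$ is a $\T$-linearized line bundle, and
\[
\LL=\omega_V+\Delta+\HH+\gamma\quad\text{in $\Pic^\T(V)_\QQ$}
\]
for some $\QQ$-divisor $\Delta$ that is supported on $\Sigma$ and has coefficients in $[0,1]$.
\end{itemize}
Since $\T$ is connected, each component of $\Sigma$ is $\T$-stable. Since $\Aff$ is affine, Theorem~\ref{thm:KV} gives
\begin{equation}\label{eqn:vanishing}
H^k(V,\LL)=0\quad\text{for $k>0$.}
\end{equation}

Let $\live(V)$ be the set of $i\in[N]$ such that $x_i$ is not identically zero on $V$. The fixed locus $V^\T$ lies over the origin, so it is projective. The degree of the fiber $\HH_p$ is a locally constant function of $p\in V^\T$ with values in $\Lambda_\QQ$. Let $\Poly(\HH)$ be the convex hull of these finitely many values.

\begin{proposition}[Base case]\label{prop:base}
Let $(V,\Sigma,\LL,\HH,\gamma)$ be an adjoint datum with $\live(V)=\emptyset$. Then $H^0(V,\LL)$ is finite-dimensional, and all of its degrees lie in $\gamma+\Poly(\HH)$.
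\end{proposition}

\begin{proposition}[Key recurrence]\label{prop:recurrence}
Let $(V,\Sigma,\LL,\HH,\gamma)$ be an adjoint datum and let $i\in\live(V)$. There are finitely many adjoint data
\[
(V_s,\ \Sigma_s,\ \LL_s,\ \HH|_{V_s},\ \gamma+r_s\beta_i),
\]
where each $V_s$ is a component of $\{x_i=0\}\subset V$ and $0\leq r_s\leq 1$, such that
\begin{equation}\label{eqn:recurrence}
(1-t^{\beta_i})\,\Hilb\big(H^0(V,\LL)\big)=\sum_s\Hilb\big(H^0(V_s,\LL_s)\big).
\end{equation}
\end{proposition}

\begin{proposition}[Initial datum]\label{prop:initial}
Let $(\Gamma,D)$ be admissible, with $\Gamma$ irreducible. There exist $V$, $\Sigma$, $\LL$ and $\HH$ such that $(V,\Sigma,\LL,\epsilon\HH,0)$ is an adjoint datum for every sufficiently small rational $\epsilon>0$, and
\[
H^k(V,\LL)\cong H^k(\Gamma,\omega_\Gamma(D))
\]
as $\T$-representations, for all $k$.
\end{proposition}

Together these give the decomposition mentioned in the introduction.

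\begin{theorem}\label{thm:hilbert}
If $(\Gamma,D)$ is admissible, then $\omega_\Gamma(D)$ has no higher cohomology, and $\Hilb\big(H^0(\Gamma,\omega_\Gamma(D))\big)$ is a finite sum of series
\begin{equation}\label{eqn:cone}
\frac{t^a}{\prod_{i\in F}(1-t^{\beta_i})}
\end{equation}
with $F\subseteq[N]$ and $a\in\Lambda\cap\Zon(F)$.
\end{theorem}
\begin{proof}
We first claim that, for any adjoint datum, $\Hilb(H^0(V,\LL))$ is a finite sum of series (\ref{eqn:cone}) with
\[
F\subseteq\live(V)\qquad\text{and}\qquad a\in\Lambda\cap\big(\gamma+\Zon(F)+\Poly(\HH)\big).
\]
Induct on $\dim V$. If $\live(V)=\emptyset$, which includes the case $\dim V=0$, this is Proposition~\ref{prop:base}. Otherwise choose $i\in\live(V)$ and apply Proposition~\ref{prop:recurrence}. By induction, the right side of (\ref{eqn:recurrence}) is a sum of series (\ref{eqn:cone}) indexed by pairs $(F',a)$ with
\[
F'\subseteq\live(V_s)\qquad\text{and}\qquad a\in\gamma+r_s\beta_i+\Zon(F')+\Poly(\HH|_{V_s}).
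\]
Since $x_i$ vanishes on $V_s$, we have $i\notin F'$. Put $F=F'\cup\{i\}$. Then $r_s\beta_i+\Zon(F')\subseteq\Zon(F)$. Also $\Poly(\HH|_{V_s})\subseteq\Poly(\HH)$. Dividing (\ref{eqn:recurrence}) by $1-t^{\beta_i}$ proves the claim.

To prove the theorem, we may treat the components of $\Gamma$ separately. Take $V,\Sigma,\LL,\HH$ from Proposition~\ref{prop:initial}. The vanishing is then (\ref{eqn:vanishing}). The polytope $\Poly(\HH)$ and the finitely many zonotopes $\Zon(F)$ are compact, while $\Lambda$ is discrete. So we may fix $\epsilon$ small enough that
\[
\Lambda\cap\big(\Zon(F)+\epsilon\,\Poly(\HH)\big)\subseteq\Zon(F)\quad\text{for every $F\subseteq[N]$.}
\]
Now apply the claim to $(V,\Sigma,\LL,\epsilon\HH,0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
Grothendieck-Serre duality for $\pi$ is a natural, hence equivariant, isomorphism
\[
R\pi_*\big(\omega_\Gamma(D)\big)[d]\ \cong\ R{\mathcal H}om\big(R\pi_*\OO(-D),\ \omega_\Aff\big)[N].
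\]
The module $\omega_\Aff$ is free, with a generator of degree $\beta_{[N]}$. Writing a bar for the involution $t^\gamma\mapsto t^{-\gamma}$, we obtain
\begin{equation}\label{eqn:duality}
(-1)^{d-N}\KK(\Gamma,\OO(-D))=t^{\beta_{[N]}}\cdot\overline{\KK(\Gamma,\omega_\Gamma(D))}.
\end{equation}
By Theorem~\ref{thm:hilbert}, $\KK(\Gamma,\omega_\Gamma(D))$ is a sum of terms $t^a\prod_{j\notin F}(1-t^{\beta_j})$ with $a\in\Lambda\cap\Zon(F)$. Such a term contributes
\[
t^{\beta_{[N]}-a}\prod_{j\notin F}(1-t^{-\beta_j})=t^{\beta_F-a}\prod_{j\notin F}(t^{\beta_j}-1)
\]
to the right side of (\ref{eqn:duality}). The map $a\mapsto\beta_F-a$ preserves $\Lambda\cap\Zon(F)$, so this is a zonotopal monomial.
\end{proof}

\section{The base case of the recurrence}\label{sec:base}

\begin{proof}[Proof of Proposition~\ref{prop:base}]
Here $V$ lies over the origin. So $V$ is projective and $H^0(V,\LL)$ is finite-dimensional. Let $\sigma$ be a nonzero section of degree $a$.

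Let $\lambda:\Lambda\to\ZZ$ be linear, and view it as a one-parameter subgroup of $\T$. If $\lambda$ avoids a certain finite set of hyperplanes, its fixed locus in $V$ is $V^\T$. Assume this. The Bia{\l}ynicki-Birula decompositions \cite{BB} for $\lambda$ and for $-\lambda$ each have a dense cell. From one of them we get $p\in V^\T$ such that the degrees $c_1,\ldots,c_n$ of the cotangent space $T_p^*V$ all satisfy $\lambda(c_j)\geq0$.

Since $V$ is irreducible, $\sigma$ vanishes to some finite order $k\geq0$ at $p$. Its leading term is a nonzero vector of degree $a$ in ${\rm Sym}^k(T_p^*V)\otimes\LL_p$. Therefore
\[
\lambda(a)\geq\lambda(\deg\LL_p).
\]

The conormal lines at $p$ of the components of $\Sigma$ through $p$ are $\T$-stable and linearly independent. So we may assume their degrees are $c_1,\ldots,c_m$. Let $\delta_1,\ldots,\delta_m$ be the coefficients of these components in $\Delta$, and set $\delta_j=0$ for $j>m$. The fiber at $p$ of the line bundle of the $j$th component is its normal line, which has degree $-c_j$. Components that miss $p$ contribute degree $0$. Hence (D.4) gives
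\[
\deg\LL_p=\sum_{j=1}^n(1-\delta_j)\,c_j+\deg\HH_p+\gamma.
\]
Since each $\delta_j\leq1$, we conclude that
\[
\lambda(a-\gamma)\ \geq\ \lambda(\deg\HH_p)\ \geq\ \min_{\Poly(\HH)}\lambda.
\]
If $a-\gamma$ were outside $\Poly(\HH)$, the opposite strict inequality would hold on a nonempty open cone of functionals. That cone contains an integral $\lambda$ avoiding the hyperplanes above, which is a contradiction.
\end{proof}

\section{The recurrence}\label{sec:recurrence}

\begin{proof}[Proof of Proposition~\ref{prop:recurrence}]
Write $x=x_i$ and $\beta=\beta_i$. Let $E_1,E_2,\ldots$ be the components of $\Sigma$, and write
\[
\Delta=\sum_j\delta_jE_j\qquad\text{and}\qquad\divisor(x)=\sum_jm_jE_j.
\]
The second expression exists by (D.2), and each $m_j\geq0$. The ideal sheaf $\OO(-\divisor(x))$ is freely generated by $x$, which has degree $\beta$. That is,
\begin{equation}\label{eqn:divx}
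\divisor(x)+\beta=0\quad\text{in $\Pic^\T(V)_\QQ$.}
\end{equation}

A {\bf jump} is a pair $(j,n)$ with $1\leq n\leq m_j$. Its {\bf time} is $(n-\delta_j)/m_j$, which lies in $[0,1]$. List the jumps by weakly increasing time, breaking ties arbitrarily. Suppose there are $M$ of them, and that the $s$th has first entry $j(s)$ and time $r_s$. Put
\[
V_s:=E_{j(s)},\qquad C_s:=V_1+\cdots+V_s,\qquad \Delta_s:=\Delta+r_s\divisor(x)-C_{s-1}.
\]
In particular, $C_0=0$ and $C_M=\divisor(x)$.

\smallskip
\noindent
($\Delta_s$ has coefficients in $[0,1]$, and coefficient $1$ along $V_s$): Let $n$ be the number of jumps with first entry $j$ among the first $s-1$. These are $(j,1),\ldots,(j,n)$. The coefficient of $E_j$ in $\Delta_s$ is $\delta_j+r_sm_j-n$.

This is nonnegative if $n=0$. It is also nonnegative if $n\geq1$, because $(j,n)$ has time at most $r_s$. If $n=m_j$, the coefficient is at most $\delta_j\leq 1$. If $n<m_j$, then $(j,n+1)$ has time at least $r_s$, so again the coefficient is at most $1$. For $j=j(s)$, the jump $(j,n+1)$ has time exactly $r_s$, so the coefficient equals $1$.

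\smallskip
\noindent
(The new data): By (D.4) and (\ref{eqn:divx}),
\begin{equation}\label{eqn:twisted}
\LL(-C_{s-1})=\omega_V+\Delta_s+\HH+(\gamma+r_s\beta).
\end{equation}
Set $\LL_s:=\LL(-C_{s-1})|_{V_s}$ and $\Sigma_s:=(\Sigma-V_s)|_{V_s}$. The variety $V_s$ is smooth and $\T$-stable, and $\Sigma_s$ is a reduced snc divisor on it. If $x_l$ is not identically zero on $V_s$, then its zero set in $V$ lies in $\Sigma-V_s$, so its zero set in $V_s$ lies in $\Sigma_s$. The restriction of an ample class is ample. Thus (D.1)--(D.3) hold.

The residue isomorphism $\omega_V(V_s)|_{V_s}\cong\omega_{V_s}$ is equivariant. So (\ref{eqn:twisted}) restricts to
\[
\LL_s=\omega_{V_s}+(\Delta_s-V_s)|_{V_s}+\HH|_{V_s}+(\gamma+r_s\beta).
\]
Since $\Sigma$ is snc, each component of $\Sigma_s$ lies on exactly one component of $\Sigma-V_s$, and that component meets $V_s$ transversally. Hence the coefficients of $(\Delta_s-V_s)|_{V_s}$ are among those of $\Delta_s$. This proves (D.4).

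\smallskip
\noindent
(The identity (\ref{eqn:recurrence})): Subtract $V_s$ from both sides of (\ref{eqn:twisted}). As $\Delta_s-V_s$ has coefficients in $[0,1]$, Theorem~\ref{thm:KV} gives $H^1(V,\LL(-C_s))=0$. Thus the sequence of graded vector spaces
\[
0\to H^0(V,\LL(-C_s))\to H^0(V,\LL(-C_{s-1}))\to H^0(V_s,\LL_s)\to0
\]
is exact. Summing over $1\leq s\leq M$ shows that the right side of (\ref{eqn:recurrence}) equals
\[
\Hilb\big(H^0(V,\LL)\big)-\Hilb\big(H^0(V,\LL(-\divisor(x)))\big).
\]
Finally, $H^0(V,\LL(-\divisor(x)))=x\cdot H^0(V,\LL)$, and multiplication by $x$ is injective and raises degree by $\beta$.
\end{proof}

\begin{example}
Let $N=1$ and let $V={\rm Spec}\,\CC[y]$ map to $\Aff$ by $x=y^2$, so that $y$ has degree $\beta/2$. Take $\Sigma=\{y=0\}$ and $\LL=\omega_V$, with $\Delta$, $\HH$ and $\gamma$ all zero. (The trivial bundle is ample, as $V$ is affine.) The two jumps have times $\frac12$ and $1$. They correspond to the generators $dy$ and $y\,dy$, and (\ref{eqn:recurrence}) reads
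\[
(1-t^\beta)\,\Hilb\big(H^0(V,\omega_V)\big)=t^{\beta/2}+t^\beta.
\]
This illustrates how a multiple component of $\divisor(x)$ produces a fractional exponent. \qed
\end{example}

\section{The initial datum}\label{sec:initial}

\begin{proof}[Proof of Proposition~\ref{prop:initial}]
Let $\varphi$, $R$ and $A$ be as in (A.3). The divisor $A$ is $\T$-stable, since the components of $D$ are. Some positive multiple of $A$ is basepoint-free.

We begin with an equivariant form of Kodaira's lemma. As $\Gamma$ is smooth and quasi-projective, it has a $\T$-linearized ample line bundle ${\mathcal M}$ \cite{Sumihiro}. The map $(\pi,\varphi):\Gamma\to\Aff\times R$ is proper and generically finite, so $(\pi,\varphi)_*{\mathcal M}^{-1}$ is a nonzero coherent sheaf. Also, $\OO(A)$ is the pullback of an ample line bundle on $\Aff\times R$. By the projection formula,
\[
H^0(\Gamma,\OO(kA)\otimes{\mathcal M}^{-1})\neq0\quad\text{for $k\gg0$.}
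\]
Fix such a $k$, and let $E$ be the zero divisor of a $\T$-eigenvector in this space. Then $E$ is effective and $\T$-stable, and $kA-E$ is ample.

By equivariant resolution of singularities \cite[Chapter~3]{Kollar}, there is a composition $\mu:V\to\Gamma$ of blow-ups along smooth $\T$-stable centers with the following property. The exceptional locus, together with the preimages of $D$, of $E$, and of $\{x_i=0\}$ for all $i\in\live(\Gamma)$, is the support of a reduced snc divisor $\Sigma$. This gives (D.1) and (D.2).

Since $\mu$ is a composition of blow-ups, there are an effective exceptional divisor $E'$ and an integer $n>0$ such that $n\mu^*(kA-E)-E'$ is ample. It remains ample after adding any nonnegative multiple of $\mu^*A$. So
\[
H:=m\,\mu^*A-n\,\mu^*E-E'
\]
is ample for all $m\geq nk$. It is supported on $\Sigma$.

Let $D'$ be the reduced divisor with support $\mu^{-1}(D)$. This is exactly the support of $\mu^*A$. Fix $m$ so large that $H$ has positive coefficient along every component of $D'$. Along each other component of $\Sigma$, the coefficient of $H$ is at most $0$. Hence, for all small rational $\epsilon>0$, the divisor $\Delta:=D'-\epsilon H$ has coefficients in $[0,1]$. Set $\LL:=\omega_V(D')$ and $\HH:=\OO(H)$. Then
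\[
\LL=\omega_V+\Delta+\epsilon\HH,
\]
so $(V,\Sigma,\LL,\epsilon\HH,0)$ is an adjoint datum.

It remains to compare cohomology. A top form with logarithmic poles along the snc divisor $D$ pulls back to one with logarithmic poles along $D'$. Conversely, $\mu$ is an isomorphism over the generic point of every prime divisor of $\Gamma$. So a local section of $\mu_*\LL$ has at most simple poles along $D$, and no other poles. Thus $\mu_*\LL=\omega_\Gamma(D)$, compatibly with the linearizations. Since $H$ is $\mu$-ample, Theorem~\ref{thm:KV} gives $R^j\mu_*\LL=0$ for $j>0$. The Leray spectral sequence now yields the required isomorphisms.
\end{proof}

This completes the proofs of Theorems~\ref{thm:hilbert}, \ref{thm:affine} and~\ref{thm:main}.

\section{Proof in type $A$ of the conjectural positivity from \cite{PY}}\label{sec:conjecture}

What is left is to round the exponents $r_\alpha$. The next lemma is the familiar integrality property of incidence matrices of directed graphs, together with its analogue for signed graphs.

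\begin{lemma}\label{lem:rounding}
Let $F\subset\ZZ^n$ be finite and let $\gamma\in\ZZ^n\cap\Zon(F)$.
\begin{itemize}
\item[(I)] If every element of $F$ has the form $e_i-e_j$, then $\gamma$ is the sum of a subset of $F$.
\item[(II)] If every element of $F$ has the form $\pm e_i\pm e_j$, $e_i$ or $2e_i$, then $\gamma=\sum_{\alpha\in F}r_\alpha\alpha$ with all $r_\alpha\in\{0,\frac12,1\}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $r$ be a vertex of the nonempty polytope $\{r\in[0,1]^F:\sum r_\alpha\alpha=\gamma\}$, and let $F_0:=\{\alpha:0<r_\alpha<1\}$. A linear dependence in $F_0$ would let us move $r$ in two opposite directions within the polytope. So $F_0$ is linearly independent. Moreover,
\begin{equation}\label{eqn:integral}
\sum_{\alpha\in F_0}r_\alpha\alpha\in\ZZ^n.
\end{equation}

(I): Here $F_0$ is the edge set of a forest on $[n]$. If it is nonempty, let $\alpha$ be the edge at a leaf $i$. The $i$th coordinate of (\ref{eqn:integral}) is $\pm r_\alpha$, which is not an integer. Hence $F_0=\emptyset$.

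(II): Suppose a coordinate $i$ is nonzero in exactly one $\alpha\in F_0$. By (\ref{eqn:integral}), $\alpha=2e_i$ and $r_\alpha=\frac12$. Discard all such $\alpha$; this preserves (\ref{eqn:integral}). Now each coordinate in use occurs in at least two vectors, and each vector uses at most two coordinates. By independence, there are no more vectors than coordinates in use. So equality holds throughout, and the remaining vectors are the edges $\pm e_i\pm e_j$ of disjoint cycles.

Along one cycle, choose signs $\varepsilon_\alpha$ so that the vectors $\varepsilon_\alpha\alpha$ cancel at all vertices except possibly one. By independence they do not cancel at that last vertex. By (\ref{eqn:integral}) at the other vertices, the numbers $\varepsilon_\alpha r_\alpha$ are all congruent modulo $\ZZ$. At the last vertex, (\ref{eqn:integral}) then gives $2r_\alpha\in\ZZ$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:typeA}]
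By Theorem~\ref{thm:main}, it is enough to consider one zonotopal monomial $t^\gamma\prod_{\alpha\in J}z_\alpha$. By Lemma~\ref{lem:rounding}(I), $\gamma=\sum_{\alpha\in I}\alpha$ for some $I\subseteq\Phi^+\setminus J$. Therefore
\begin{equation}\label{eqn:expand}
t^\gamma\prod_{\alpha\in J}z_\alpha=\prod_{\alpha\in I}(1+z_\alpha)\prod_{\alpha\in J}z_\alpha=\sum_{J\subseteq J'\subseteq I\cup J}\ \prod_{\alpha\in J'}z_\alpha,
\end{equation}
which is square-free positive.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alltypes}]
Let $\rho$ be half the sum of the positive roots. By the Weyl character formula, the irreducible representation of ${\rm Lie}(\G)$ with highest weight $\rho$ has character $e^{-\rho}\prod_{\alpha\in\Phi^+}(1+e^\alpha)$; cf.~\cite{Kostant}. The convex hull of its weights is thus $-\rho+\Zon(\Phi^+)$. For any irreducible representation, every point of the weight polytope that is congruent to the highest weight modulo $\Lambda$ is a weight. Hence each point of $\Lambda\cap\Zon(\Phi^+)$ is a sum of distinct positive roots.

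For (I), apply this to the exponent $\gamma$ of each zonotopal monomial (\ref{eqn:zonmon}). For (II), note that every Laurent monomial in the expansion of (\ref{eqn:zonmon}) has its exponent in $\Zon(\Phi^+\setminus J)+\Zon(J)=\Zon(\Phi^+)$. Part (III) is Lemma~\ref{lem:rounding}(II).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:matrices}]
Let $\Aff$ be the space of matrices and $\T=(\CC^*)^{p+q}$. The coordinates have degrees $e_i-e_{p+j}$, which lie in an open half-space. Let $\Gamma\to\Omega$ be a projective equivariant resolution. Then $(\Gamma,0)$ is admissible, with $R$ a point and $A=0$. Since $\Omega$ has rational singularities, its $K$-polynomial is $\KK(\Gamma,\OO)$. By Theorem~\ref{thm:affine}, Lemma~\ref{lem:rounding}(I) and (\ref{eqn:expand}),
\[
(-1)^{{\rm codim}\,\Omega}\,\KK(\Gamma,\OO)=\sum_Jn_J\prod_{(i,j)\in J}\left(\frac{a_i}{b_j}-1\right)
\]
for some integers $n_J\geq0$, as required.
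\end{proof}

We close by showing that, in general, square-free positivity cannot be obtained from Theorem~\ref{thm:main} one term at a time.

\begin{example}\label{exa:B2}
In type $B_2$, let $\Phi^+=\{\alpha,\beta,\alpha+\beta,2\alpha+\beta\}$. Since $\alpha+\beta=\frac12\beta+\frac12(2\alpha+\beta)$, the product
\[
f=t^{\alpha+\beta}z_\alpha z_{\alpha+\beta}=z_\alpha z_{\alpha+\beta}+z_\alpha z_{\alpha+\beta}^2
\]
is a zonotopal monomial. Suppose it were square-free positive, and compare terms of lowest order at $t=1$. No cancellation can occur among these terms. The only way to write $\alpha(\alpha+\beta)$ as a sum of products of two distinct positive roots is the obvious one. So $z_\alpha z_{\alpha+\beta}^2$ would be square-free positive, and $\alpha(\alpha+\beta)^2$ would be a sum of products of three distinct positive roots. However, the coefficient of $\alpha^3$ in each such product is even.

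We do not claim that $f$ is a structure constant. Whether every $(-1)^{\ell(w)-\ell(u)-\ell(v)}K_{u,v}^w$ is square-free positive outside type $A$ remains open. \qed
\end{example}

\end{document}
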